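\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\BB{{\mathbb B}}
\def\sO{{\mathcal O}}
\def\be{{\mathbf e}}

\title[Non-Weierstrass semigroups]{Most Semigroups with Many Generators\\ are Not Weierstrass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A numerical semigroup is Weierstrass if it is the set of pole orders of the functions on a smooth projective curve that are regular away from one point. Eisenbud and Schreyer found an obstruction to this property for semigroups with four generators and six relations.

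We extend their obstruction to any number of generators and relations. Counting semigroups by the size of their generators, we deduce that a positive proportion of those with $e$ generators are not Weierstrass for every $e\geq4$, which is the largest possible range. A second obstruction shows that this proportion tends to $1$ exponentially fast as $e$ grows, although it is less than $1$ for each $e$.

Both obstructions are valid in every characteristic.
\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a \emph{numerical semigroup}, that is, a submonoid of the non-negative integers with finite complement. We say that $S$ is \emph{Weierstrass} over an algebraically closed field $k$ if there are a smooth projective curve $X$ over $k$ and a point $\infty\in X$ such that $S$ is the set of pole orders of the regular functions on $X\setminus\{\infty\}$. We call $S$ \emph{non-Weierstrass} if this happens over no such field.

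Over $\CC$, all semigroups with at most three generators are Weierstrass (see \cite{ES,Ko1}). Eisenbud and Schreyer \cite[Theorem 2.9]{ES} proved that their \emph{degree-special} semigroups, which have four generators and a free resolution with ranks $1,6,8,3$, are non-Weierstrass. Our Theorem~\ref{first} removes the restrictions on the number of generators and on the ranks, and replaces their degree conditions by a weaker lifting condition. Together with a second criterion, Theorem~\ref{second}, it shows that non-Weierstrass semigroups are common.

\begin{maintheorem}
Let $\mathcal S_e(N)$ be the set of numerical semigroups with exactly $e$ minimal generators, all at most $N$.
\begin{enumerate}
\item For each $e\geq4$ there is $c_e>0$ such that, for all large $N$, a fraction at least $c_e$ of $\mathcal S_e(N)$ is non-Weierstrass, and a fraction at least $c_e$ is Weierstrass over $\CC$.
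\item There are absolute constants $C,c>0$ such that, for every $e\geq4$,
$$
\liminf_{N\to\infty}\frac{\#\{S\in\mathcal S_e(N)\mid S\text{ is non-Weierstrass}\}}{\#\mathcal S_e(N)}\ \geq\ 1-C\exp(-ce).
$$
\end{enumerate}
\end{maintheorem}

The two criteria work in the same way. If $S$ came from a curve, then some of its relations could be lifted, by successive approximation, to exact identities among regular functions. These identities produce a rational function that is integral over the ring of regular functions but whose pole order is not in $S$. This is impossible on a smooth curve.

Part (1) is proved in Section~\ref{positive} and part (2) in Section~\ref{most}. No machine computation is used.

\subsection*{Background and history}
The question of which semigroups are Weierstrass goes back to Hurwitz. Pinkham \cite{Pi} translated it into the existence of a graded smoothing of the semigroup ring. Buchweitz \cite{Bu1} found the first counterexample by counting quadratic differentials, and Torres \cite{To} and Komeda \cite{Ko2} obtained others from coverings of curves. The examples of \cite{ES}, beginning with the semigroup generated by $6,9,13,16$, come from a subcomplex with ranks $1,4,4,1$ that survives in every graded deformation. That idea is the basis of Section~\ref{complexes}.

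These constructions give infinite families, but do not say how frequent the phenomenon is for a given number of generators. Kaplan and Ye \cite{KY} studied frequency for semigroups ordered by genus, and showed that Buchweitz's test excludes only a proportion tending to $0$. Ordering by the size of the generators is customary in the study of Frobenius numbers, and we use Marklof's equidistribution theorem \cite{Ma} from that subject.

Several other ideas are borrowed. The binomial complexes of Proposition~\ref{quad} are the syzygy quadrangles of Peeva and Sturmfels \cite{PS}. The smoothings in Section~\ref{positive} follow Komeda's method of torus embeddings \cite{Ko1}. Section~\ref{roots} uses simplices attached to lattice points as in \cite{BHS}, and linear forms on the relations as in Buchweitz's description of first-order deformations \cite{Bu2}.

\subsection*{Notation}
Let $S$ be generated by $a=(a_1,\dots,a_e)$. Write $R=k[t^s\mid s\in S]=P/I$, where $P=k[x_1,\dots,x_e]$ and $\deg x_i=a_i$. For $z\in\ZZ^e$ put $\deg z=\sum a_iz_i$, and let $L$ be the lattice of vectors of degree $0$. The ideal $I$ is generated by the binomials $f_z=x^{z^+}-x^{z^-}$ with $z\in L$. Inequalities, maxima, minima, absolute values and positive parts of vectors are taken coordinatewise.

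If $S$ is the semigroup of $\infty\in X$, we write $\sO$ for the ring of regular functions on $X\setminus\{\infty\}$. It is integrally closed. Taking for $t$ a function with a simple pole at $\infty$, we have $\sO\subset k((t^{-1}))$, and $S$ is the set of degrees of the nonzero elements of $\sO$. A \emph{lift} of $ct^s\in R_s$, or of a form in $P_s$ with this image, is an element of $\sO$ equal to $ct^s$ plus terms of lower degree. We allow $c=0$.

\section{Equidistribution and mean values}

We collect here the facts we need from the geometry of numbers. Let $n=e-1\geq3$ and $V=\{z\in\RR^e\mid\sum z_i=0\}$, with volume measured in the first $n$ coordinates. We use the norm $\|z\|=\sum z_i^+=\frac12\sum|z_i|$ on $V$. For $b\in\RR^e$ set
$$\Delta(b)=\{z\in V\mid z\leq b\}.$$
We call $s=\sum b_i$ the \emph{size} of $\Delta(b)$. If $s<0$ then $\Delta(b)$ is empty. Otherwise it is a simplex of diameter $s$ and volume $s^n/n!$. Note that $\Delta(b)\cap\Delta(b')=\Delta(\min(b,b'))$. The ball of radius $s$ is the difference body of such a simplex, and has volume $\binom{2n}{n}s^n/n!$ \cite{RS}.

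Let $\mu$ be the invariant probability measure on the space of lattices of covolume $1$ in $V$. Nonempty open sets have positive measure. To $a$ we attach the lattice
$$\Lambda_a=(a_1\cdots a_e)^{-1/n}\{(a_1z_1,\dots,a_ez_e)\mid z\in L\},$$
which has covolume $1$. The rescaling $L\to\Lambda_a$ respects coordinatewise inequalities, and turns the degree into a positive multiple of the sum of the coordinates.

\begin{proposition}[Marklof]\label{equi}
Let $U$ be an open set of lattices. Among the $a\in\{1,\dots,N\}^e$ with greatest common divisor $1$, the fraction with $\Lambda_a\in U$ has lower limit at least $\mu(U)$ as $N\to\infty$.
\end{proposition}

This follows from \cite[Theorem 7]{Ma}. It is stated in terms of lattices in \cite[Theorem 3]{MS}, with fixed diagonal weights in place of the $a_i$, and with $a/N$ in any bounded region with null boundary on which the last coordinate is largest. Our form results by cutting the cube into small regions and permuting coordinates.

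If some $a_i$ is a redundant generator, then $\Lambda_a$ has a nonzero vector of norm at most $N(a_1\cdots a_e)^{-1/n}$. This tends to $0$ when all the $a_j/N$ are bounded below. So almost every $a$ is a minimal system of generators, and Proposition~\ref{equi} gives lower bounds for proportions in $\mathcal S_e(N)$.

\begin{proposition}[Siegel \cite{Si}, Rogers \cite{Ro}]\label{mean}
Let $\Lambda$ be a $\mu$-random lattice, let $s<n$, and let $Z\subset V^s$ be measurable.
\begin{enumerate}
\item The expected number of linearly independent $s$-tuples in $\Lambda^s\cap Z$ is $\vol Z$. The expected number of those that extend to a basis of $\Lambda$ is $\vol Z/(\zeta(n)\cdots\zeta(n-s+1))$.
\item For $s=1$, the number of nonzero points of $\Lambda$ in $Z$ has variance at most an absolute constant times $\vol Z$.
\end{enumerate}
\end{proposition}

For the constant in (2) see \cite[Section 4.1]{AM}.

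\section{Special complexes and non-Weierstrass semigroups}\label{complexes}

By a \emph{special complex} for $S$ we mean a graded acyclic complex
$$
P\xleftarrow{\ \phi_1\ }P^4\xleftarrow{\ \phi_2\ }P^4\xleftarrow{\ y\ }P(-d)\longleftarrow0
$$
in which the entries $y_1,\dots,y_4$ of $y$ are a regular sequence of forms of positive degree, and the entries $f_1,\dots,f_4$ of $\phi_1$ lie in $I$ and have no common factor. The shifts in the middle terms are suppressed. We put $I'=(f_1,\dots,f_4)$.

\begin{theorem}\label{first}
Suppose that $S$ has a special complex such that
\begin{enumerate}
\item[(a)] the map $\Tor_3^P(P/I',k)\to\Tor_3^P(R,k)$ is nonzero;
\item[(b)] every homomorphism $I'\to R$ of negative degree lifts to a homomorphism $I'\to P/I'$.
\end{enumerate}
Then $S$ is not Weierstrass over $k$.
\end{theorem}

\begin{proof}
\emph{A universal complex.} Let $Y$ be a column of four variables and let $\Theta_1,\dots,\Theta_4$ be generic alternating $4\times4$ matrices. Let $M$ be the matrix with rows $(\Theta_iY)^t$. Since $MY=0$, the columns of the adjugate of $M$ are multiples of $Y$. Thus $\adj M=Y\Phi$ for a row $\Phi=(\Phi_1,\dots,\Phi_4)$ of polynomials that are quadratic in $Y$, and
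$$\Phi M=0.$$
This says that the alternating matrix $\sum\Phi_i\Theta_i$ annihilates $Y$. By exactness of the Koszul complex, its entries are, up to sign, the complementary $2\times2$ minors of $(Y\mid\nu)$ for some column $\nu$ that is linear in $Y$. Write $\nu=QY$, where $Q$ is a matrix of polynomials in the entries of the $\Theta_i$. Then
\begin{equation}\label{minors}
\text{the $2\times2$ minors of $(Y\mid QY)$ lie in $(\Phi_1,\dots,\Phi_4)$.}
\end{equation}

The rows of $\phi_2$ are relations on the regular sequence $y$. Hence $\phi_2=M(\pi)$ for some tuple of forms $\pi=(y,\theta_1,\dots,\theta_4)$, with the $\theta_i$ alternating. Give the variables the corresponding formal degrees. Then $M$ and $\Phi$ are homogeneous, and we may take $Q$ homogeneous. Since $\phi_2$ has rank $3$ and the $f_i$ have no common factor, the left kernel of $\phi_2$ is $P\phi_1$. So $\Phi(\pi)$ is a multiple of $\phi_1$. The factor is a nonzero constant, because the $3\times3$ minors of $\phi_2$ generate an ideal of codimension at least $2$ \cite{BE}. We may therefore assume $\Phi(\pi)=\phi_1$.

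\smallskip
\emph{An integer outside $S$.} By \eqref{minors}, sending $y_i$ to $\nu_i(\pi)$ defines a homomorphism from $J=(y_1,\dots,y_4)$ to $P/I'$. Up to signs, it is covered by the following map from the Koszul resolution of $J$ to the special complex: $\nu(\pi)$ in homological degree $0$, the four alternating forms $\theta_i$ in degree $1$, and the identity in degrees $2$ and $3$. By (a), the composite $J\to R$ is nonzero on $\Tor_3(-,k)$, so it does not factor through $P$.

In particular the composite is nonzero. As $\nu(\pi)=Q(\pi)y$, some $y_i$, say $y_1$, is not in $I$. The composite is thus multiplication by the homogeneous fraction $\nu_1(\pi)/y_1=ct^h$, and this fraction is not in $R$. Hence $c\neq0$ and $h\notin S$.

\smallskip
\emph{Successive approximation.} Suppose that $S$ is Weierstrass. We claim that $\pi$ has a lift $\tilde\pi$ with $\Phi(\tilde\pi)=0$. Start with any lift. If $\Phi(\tilde\pi)\neq0$, let $m$ be the largest integer such that $\deg\Phi_i(\tilde\pi)\leq\deg f_i-m$ for all $i$. Since $f_i\in I$, we have $m>0$. Let $\rho_i\in R$ be the term of $\Phi_i(\tilde\pi)$ of degree $\deg f_i-m$. The identity $\Phi M=0$ gives $\rho\phi_2=0$, so $\rho$ defines a homomorphism $I'\to R$ of degree $-m$.

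By (b), $\rho$ is the image of a row $g$ over $P$ such that $g\phi_2=-\phi_1\psi$ for some matrix $\psi$. Then $\phi_1\psi y=0$, so $\psi y=-\phi_2y'$ for some column $y'$. If $\psi_i$ denotes the transpose of the $i$-th row of $\psi$, this says that $\psi_i-\theta_iy'$ is a relation on $y$. Hence $\psi_i=\theta_iy'+\theta_i'y$ with $\theta_i'$ alternating. We make all these choices homogeneously, so that the degrees in $\pi'=(y',\theta'_1,\dots,\theta_4')$ are $m$ less than those in $\pi$.

Modulo $\epsilon^2$ we now have $M(\pi+\epsilon\pi')=\phi_2+\epsilon\psi$. Write $\Phi(\pi+\epsilon\pi')=\phi_1+\epsilon g'$. Then $g'\phi_2=-\phi_1\psi=g\phi_2$. So $g-g'$ is $\phi_1$ times a form of degree $-m$, and therefore $g=g'$. By Taylor's formula, subtracting a lift of $\pi'$ from $\tilde\pi$ cancels the terms $\rho_i$ and increases $m$. Nonzero elements of $\sO$ have non-negative degree, so after finitely many steps $\Phi(\tilde\pi)=0$.

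\smallskip
By \eqref{minors}, $\tilde y$ is now an eigenvector of $Q(\tilde\pi)$, with eigenvalue
$$\nu_1(\tilde\pi)/\tilde y_1=ct^h+\text{lower terms}.$$
This rational function is integral over $\sO$, and so belongs to $\sO$. Thus $h\in S$, a contradiction.
\end{proof}

\begin{remark}
Degree-special semigroups satisfy (a) and (b), so Theorem~\ref{first} contains the result of \cite{ES} about them. For such a semigroup there is a special complex that is termwise a summand of the minimal resolution $F$ of $R$, which gives (a).

For (b), represent a homomorphism of negative degree by a row $g$. Express $g\phi_2$ in the six generators of $I$ by a $6\times4$ matrix $\psi$. Then $\psi y$ is a syzygy of degree less than $d$. By condition (1) of \cite[Proposition 2.4]{ES} it involves only the first four generators of $F_2$, so its last two entries vanish. The last two rows of $\psi$ are therefore relations on $y$, and their entries lie in $J$. By condition (2) there, three entries in each of these rows have degree less than every $a_i$. These entries vanish, and then so does the fourth. Thus $g\phi_2$ has entries in $I'$.
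\end{remark}

\begin{corollary}\label{low}
If $S$ has a special complex with $I'=I$ in all degrees less than $d$, then $S$ is not Weierstrass over $k$.
\end{corollary}

\begin{proof}
The module $\Tor_3(I/I',k)$ vanishes in degree $d$, which gives (a). The generators of $I'$ and their relations have degrees less than $d$, and $R=P/I'$ in these degrees, which gives (b).
\end{proof}

Special complexes can be read off from the lattice $L$.

\begin{proposition}\label{quad}
Let $u,v\in L$, and suppose that each of the sign patterns $(+,+)$, $(+,-)$, $(-,-)$, $(-,+)$ occurs among the pairs $(u_i,v_i)$. Then $I'=(f_u,f_v,f_{u+v},f_{u-v})$ is the ideal of a special complex with $d=\deg f_u+\deg f_v$. If moreover each ideal $I'+(x_i)$ has codimension at least $3$, then $f_z\in I'$ for all $z\in\ZZ u+\ZZ v$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_4$ be the products of the $x_i^{\min(|u_i|,|v_i|)}$ over the indices with the four sign patterns, in the order listed. They involve disjoint sets of variables, so they form a regular sequence. There are monomials $A,B,C,D$ with
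\begin{align*}
f_u&=Ay_1y_2-By_3y_4,& f_{u+v}&=ACy_1^2-BDy_3^2,\\
f_v&=Cy_1y_4-Dy_2y_3,& f_{u-v}&=ADy_2^2-BCy_4^2.
\end{align*}
Take $\phi_1=(f_u,f_v,f_{u+v},f_{u-v})$ and
$$
\phi_2=\begin{pmatrix}
-Cy_4&-Dy_3&Dy_2&Cy_1\\
Ay_2&-Ay_1&-By_4&By_3\\
0&y_4&0&-y_2\\
y_3&0&-y_1&0
\end{pmatrix}.
$$
Then $\phi_1\phi_2=0$ and $\phi_2y=0$, and the $3\times3$ minors of $\phi_2$ generate $(y_1,\dots,y_4)I'$. The binomials $f_u,f_v$ are coprime, since $u,v$ are linearly independent. So the complex is acyclic by \cite{BE}.

An associated prime of $P/I'$ has codimension at most $3$, by the Auslander--Buchsbaum formula. It therefore does not contain all the $y_i$, so the last map splits there and the codimension is $2$. Under the additional hypothesis no variable is a zerodivisor modulo $I'$. The last assertion follows, because it holds after inverting the variables.
\end{proof}

\begin{example}
Let $p,q$ be coprime positive integers with $pq\geq7p+2q$. Any semigroup generated by $2p,\,3p,\,q,\,p+q$ and any further integers $\geq7p+2q$ is non-Weierstrass. Indeed, take $u=(1,-1,-1,1,0,\dots)$ and $v=(2,-1,1,-1,0,\dots)$. Then
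$$I'=(x_1x_4-x_2x_3,\ x_1^2x_3-x_2x_4,\ x_1^3-x_2^2,\ x_4^2-x_1x_3^2),$$
and both parts of Proposition~\ref{quad} apply, with $d=7p+2q$. An integer less than $pq$ is a non-negative combination of $p$ and $q$ in at most one way. So if $\deg f_z<d$, then $z$ is supported on the first four coordinates and $2z_1+3z_2+z_4=z_3+z_4=0$. This means that $z\in\ZZ u+\ZZ v$, and Corollary~\ref{low} applies.
\end{example}

\section{Semigroups with a fixed number of generators}\label{positive}

\begin{proof}[Proof of part (1) of the Main Theorem]
By Proposition~\ref{equi} it suffices to find a nonempty open set of lattices for each of the two behaviors.

\smallskip
\emph{Non-Weierstrass semigroups.} Let $U$ be the set of lattices containing vectors $u,v$ with
$$v_1>u_1>0,\quad -v_2>u_2>0,\quad u_3<v_3<0,\quad -u_i>v_i>0\ \ (i\geq4),$$
such that every lattice vector of norm at most $\|u\|+\|v\|$ lies in $\ZZ u+\ZZ v$. This set is open. The inequalities hold for
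$$u=\Bigl(2,2,-2,\tfrac{-2}{e-3},\dots,\tfrac{-2}{e-3}\Bigr),\qquad v=\Bigl(3,-3,-1,\tfrac1{e-3},\dots,\tfrac1{e-3}\Bigr).$$
Adding to $\ZZ u+\ZZ v$ a large dilate of a lattice in a complementary subspace, and rescaling, shows that $U$ is not empty.

Suppose that $\Lambda_a\in U$, and regard $u,v$ as elements of $L$. The binomial $f_{u+v}$ is a power of $x_1$ minus a monomial involving all the other variables, and the same holds for $f_{u-v}$ and $x_2$. At a zero of $I'$ on a coordinate hyperplane we thus have $x_1=x_2=0$, and then $f_u$ gives $x_3\cdots x_e=0$. So both parts of Proposition~\ref{quad} apply. By the definition of $U$ we have $I'=I$ in degrees less than $d$. Corollary~\ref{low} now applies over every $k$.

\smallskip
\emph{Weierstrass semigroups.} Let $U'$ be the set of lattices generated by vectors $r_1,\dots,r_e$ with sum $0$ and with $(r_i)_j<0$ for all $j\neq i$. This too is open and nonempty. Suppose that $\Lambda_a\in U'$, regard the $r_i$ as elements of $L$, and put $c_{ij}=-(r_i)_j$.

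In $\CC^{e(e-1)}$, with coordinates $Z_{ij}$ for $i\neq j$, let $T$ be defined by the binomials
$$\prod_{i\neq j}Z_{ij}^{(w_j-w_i)^+}-\prod_{i\neq j}Z_{ij}^{(w_j-w_i)^-},\qquad w\in\ZZ^e.$$
They generate the Lawrence ideal of the lattice $\{(w_j-w_i)_{i<j}\}$. This lattice is unimodular, because the incidence matrix of a directed graph is totally unimodular. So $T$ is a normal toric variety of codimension $n$ \cite[Theorem 1.2]{BPS}, and it is Cohen--Macaulay \cite{Ho}.

The substitution $Z_{ij}=x_j^{c_{ij}}$ turns these binomials into monomial multiples of the $f_z$, where $z=\sum w_ir_i$, and gives exactly $f_{r_i}$ when $w$ is the $i$-th unit vector. The resulting ideal agrees with $I$ on the torus, and its only zero outside the torus is the origin. It therefore has codimension $n$. A perfect ideal remains perfect under a substitution that preserves its codimension, so this ideal is unmixed and equals $I$.

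For the same reason, the substitution $Z_{ij}=x_j^{c_{ij}}+\gamma_{ij}s^{c_{ij}a_j}$, with $\gamma_{ij}\in\CC$ and $\deg s=1$, defines a flat graded deformation of $R$ over $\CC[s]$. Its fiber at $s=1$ is the fiber over $\gamma$ of the map
$$\CC^e\times T\to\CC^{e(e-1)},\qquad(x,Z)\mapsto(Z_{ij}-x_j^{c_{ij}}).$$
The source is normal of dimension $e(e-1)+1$, so a general fiber misses its singular locus, and is smooth by generic smoothness. By Pinkham's theorem \cite[Theorem 13.9]{Pi} (see also \cite[Proposition 1.1]{ES}), a semigroup with such a graded smoothing is Weierstrass.
\end{proof}

\section{Root systems and non-Weierstrass semigroups}\label{roots}

The lattices in $U$ have two vectors much shorter than the rest. To treat most lattices we need a criterion that tolerates many other relations of low degree.

Let $\be_1,\dots,\be_r$ be the standard basis of $\ZZ^r$, with $r\geq2$. A \emph{root} is one of the vectors $\pm\be_j$ or $\pm\be_j\pm\be_l$ with $j\neq l$; these form the root system $B_r$. A set of roots is \emph{large} if, for some $j_0$, it contains $\be_j$ or $\be_j+\be_{j_0}$ for every $j\neq j_0$.

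Given vectors $u_1,\dots,u_r$ in a lattice $\Lambda\subset V$, write $u(c)=\sum c_ju_j$. An \emph{edge} in the direction of a root $\alpha$ is a pair $\{p,p+u(\alpha)\}$ with $p\in\Lambda$. Its \emph{simplex} is
$$\Delta\bigl(\max(p,p+u(\alpha))\bigr)=\Delta(p+u(\alpha)^+),$$
which contains both endpoints and has size $\|u(\alpha)\|$.

\begin{definition}
The vectors $u_1,\dots,u_r$ are a \emph{frame} of $\Lambda$ if the following hold.
\begin{enumerate}
\item[(F1)] Whenever one edge is chosen in each direction of a large set, and their simplices have a common point, the edges have a common endpoint.
\item[(F2)] The simplex $\Delta(b)$, where $b=u_1^++u_2^+-\min(|u_1|,|u_2|)$, contains no point of $\Lambda$.
\end{enumerate}
\end{definition}

For fixed $r$, the lattices that have a frame form an open set. Indeed, near a given lattice and up to translation, each condition involves finitely many lattice vectors and is expressed by strict inequalities. We will also use the identity
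\begin{equation}\label{b}
2b=u_1+u_2+\bigl||u_1|-|u_2|\bigr|.
\end{equation}

\begin{theorem}\label{second}
If $\Lambda_a$ has a frame, then $S$ is non-Weierstrass.
\end{theorem}

\begin{proof}
Regard the $u_j$ as elements of $L$. Condition (F2) says that $h=\deg b$ is not in $S$.

\smallskip
\emph{Factoring the binomials.} The hyperplanes orthogonal to the roots cut $\RR^r$ into chambers. These are the images of $\{c_1\geq\dots\geq c_r\geq0\}$ under signed permutations. The simple roots $\alpha_1,\dots,\alpha_r$ of a chamber are a basis of $\ZZ^r$. The dual basis $\sigma_1,\dots,\sigma_r$ spans the chamber and lies in $\Sigma=\{0,\pm1\}^r\setminus\{0\}$.

Let $\ell_i\in\ZZ^r$ be the vector of $i$-th coordinates of $u_1,\dots,u_r$. Expand it in the dual basis of a closed chamber containing it:
$$\ell_i=\sum_{\sigma\in\Sigma}w_{\sigma,i}\,\sigma,\qquad w_{\sigma_j,i}=\langle\ell_i,\alpha_j\rangle\geq0,$$
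the other coefficients being $0$. The result does not depend on the chamber. This defines vectors $w_\sigma\in\ZZ_{\geq0}^e$. Any function $F$ that is linear on each chamber satisfies $F(\ell_i)=\sum w_{\sigma,i}F(\sigma)$. Call $\sigma$ \emph{odd} if $\langle\sigma,\be_1+\be_2\rangle$ is odd. Using \eqref{b} for the last formula, we obtain, for $c\in\ZZ^r$ and each root $\alpha$,
\begin{equation}\label{w}
u(c)=\sum_\sigma\langle\sigma,c\rangle w_\sigma,\quad
u(\alpha)^+=\sum_\sigma\langle\sigma,\alpha\rangle^+w_\sigma,\quad
2h=\sum_{\sigma\text{ odd}}\deg w_\sigma.
\end{equation}

Suppose that $S$ is Weierstrass over $k$. Choose lifts $M_\sigma\in\sO$ of the monomials $x^{w_\sigma}$, and put
$$\chi(c)=\prod_\sigma M_\sigma^{\langle\sigma,c\rangle}.$$
This is a homomorphism from $\ZZ^r$ to $1+t^{-1}k[[t^{-1}]]$. We will change the lifts so that $\chi$ is trivial. Then $\chi(\be_1+\be_2)=1$ shows that $\prod_{\sigma\text{ odd}}M_\sigma$ is the square of a rational function. That function is integral over $\sO$ and has degree $h$ by \eqref{w}, contradicting $h\notin S$.

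\smallskip
\emph{The leading error.} If $\chi$ is not trivial, there are $m>0$ and a nonzero additive map $\lambda\colon\ZZ^r\to k$ such that
$$\chi(c)=1+\lambda(c)t^{-m}+\text{lower terms}\qquad\text{for all }c.$$
Let $\Omega$ be the set of roots on which $\lambda$ is nonzero. Some $\be_{j_0}$ lies in $\Omega$, so $\Omega$ is large. For $\alpha\in\Omega$, the element
$$\prod_\sigma M_\sigma^{\langle\sigma,\alpha\rangle^+}-\prod_\sigma M_\sigma^{\langle\sigma,\alpha\rangle^-}\in\sO$$
has degree exactly $\deg u(\alpha)^+-m$, so this number is in $S$. In particular $m\leq\max_j\deg u_j^+$.

Fix $q\in\ZZ^e$ of degree $m$. For each $\alpha\in\Omega$ there is then $p_\alpha\in L$ with $q\leq p_\alpha+u(\alpha)^+$. Since $\deg q>0$, the simplices of the edges $\{p_\alpha,p_\alpha+u(\alpha)\}$ have a common point. By (F1) the edges have a common endpoint $p$. Put $\tau=p-q$, a vector of degree $-m$. In each pair $\pm\alpha$ in $\Omega$ we can choose the sign so that $\tau+u(\alpha)^+\geq0$. With that sign,
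\begin{equation}\label{side}
\langle\ell_i,\alpha\rangle\geq-\tau_i>0\qquad\text{for every $i$ with }\tau_i<0.
\end{equation}

\smallskip
\emph{Removing the error.} There is at least one $i$ with $\tau_i<0$. For such an $i$, choose a chamber containing $\ell_i$, and expand $\lambda$ in its dual basis:
$$\lambda=\sum_{\sigma\in\Sigma}\lambda_\sigma\langle\sigma,-\rangle,\qquad\lambda_{\sigma_j}=\lambda(\alpha_j),$$
the other coefficients being $0$.

We claim that the $\lambda_\sigma$ do not depend on $i$. By \eqref{side}, no two of the chosen chambers are separated by a hyperplane $\alpha^\perp$ with $\alpha\in\Omega$. So we can pass from one to another, one wall at a time, crossing only walls $\alpha_j^\perp$ with $\lambda(\alpha_j)=0$. Such a crossing changes only the member $\sigma_j$ of the dual basis, whose coefficient is $0$. This proves the claim.

Now let $\lambda_\sigma\neq0$ and $\tau_i<0$. In the chamber chosen for $i$, the vector $\sigma$ is dual to a simple root in $\Omega$, so $w_{\sigma,i}\geq-\tau_i$ by \eqref{side}. Hence $w_\sigma+\tau\geq0$ whenever $\lambda_\sigma\neq0$. For each such $\sigma$, subtract from $M_\sigma$ a lift of $\lambda_\sigma x^{w_\sigma+\tau}$. This multiplies $\chi(c)$ by $1-\lambda(c)t^{-m}+\cdots$, and so either makes $\chi$ trivial or increases $m$. Since $m$ is bounded, $\chi$ is trivial after finitely many steps.
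\end{proof}

\section{Semigroups with many generators}\label{most}

By Theorem~\ref{second} and Proposition~\ref{equi}, part (2) of the Main Theorem follows from the next result.

\begin{theorem}\label{frames}
There are $r$ and $c>0$ such that, as $n\to\infty$, a random lattice in $V$ has a frame of $r$ vectors with probability $1-O(\exp(-cn))$.
\end{theorem}

The frame will consist of $r$ nearly shortest vectors. Their coordinates behave like independent random variables, and this controls the edges in their span. The other edges are controlled by the fact that a simplex has about $4^{-n}$ times the volume of its difference body.

\subsection{A probabilistic model}
Let $\xi_1,\xi_2,\dots$ be independent random variables with density $\frac14\exp(-|x|/2)$. Put $\xi(c)=\sum c_j\xi_j$, and write $|c|_2$ for Euclidean length. An edge of $\ZZ^r$ is a pair $E=\{p,p+\alpha\}$ with $\alpha$ a root, and we set
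$$\xi_E=\max(\xi(p),\xi(p+\alpha)).$$
A \emph{fan} is a family of edges $E_j$, indexed by a subset of $\{1,\dots,r\}$, whose directions are either $\alpha_j=\be_j$ for all $j$, or $\alpha_j=\be_j+\be_{j_0}$ for all $j$, with $j_0$ outside the index set. We use the same word for edges in a lattice $\Lambda$. A large set of roots contains the directions of a fan with at least $(r-1)/2$ members.

The second moment of $\xi(c)$ is a constant times $|c|_2^2$, and the fourth is at most a constant times $|c|_2^4$. By H\"older's inequality and symmetry there is an absolute constant $\kappa>0$ with
\begin{equation}\label{kappa}
\EE\,\xi(c)^+\geq\kappa|c|_2.
\end{equation}
Call an edge of $\ZZ^r$ \emph{near} if both endpoints have length at most $8/\kappa$. Up to renumbering coordinates there are finitely many near edges, with a bound independent of $r$.

\begin{lemma}\label{model}
There are $\delta\in(0,\frac1{10})$ and integers $m_1,m_2$, independent of $r$, with the following properties.
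\begin{enumerate}
\item If $E$ is near and $0\notin E$, then $\EE(-\xi_E)^+>\delta$.
\item If a fan of $m_1$ edges has $0$ as a common endpoint, then $\EE\min_j\xi_{E_j}<\delta$.
\item If a fan consists of $m_2$ near edges, no $m_1$ of which have a common endpoint, then $\EE\min_j\xi_{E_j}<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Roots are primitive vectors. So if $0\notin E$, the segment spanned by $E$ misses $0$, and some linear form is negative on it. Thus $\xi_E$ takes arbitrarily negative values with positive probability. As there are finitely many cases, a suitable $\delta$ exists.

(2) Here $\xi_{E_j}=(\pm\xi(\alpha_j))^+$. Conditionally on $\xi_{j_0}$, if it occurs, these variables are independent, and each vanishes with a probability bounded below in terms of $\xi_{j_0}$. So the probability that their minimum is nonzero tends to $0$ as $m_1\to\infty$. By the Cauchy--Schwarz inequality, so does its expectation.

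(3) Write $E_j=\{p_j,p_j+\alpha_j\}$. The union $Z_j$ of the supports of $p_j$ and $\alpha_j$ has bounded size and contains $j$. Let $m\geq m_1$. If $m_2$ is large enough, the sunflower lemma \cite{ER} and the pigeonhole principle give $m$ indices $j$ with the following properties:
\begin{itemize}
\item $Z_j=Z\sqcup Z_j'$, where the $Z_j'$ are pairwise disjoint and $j\in Z_j'$;
\item $p_j=p+p_j'$, where $p$ is independent of $j$ and supported on $Z$, and $p_j'$ is supported on $Z_j'$;
\item the pairs $(p_j',\be_j)$ are the same up to renumbering coordinates.
\end{itemize}
Put $E_j'=\{p_j',p_j'+\be_j\}$ and $\alpha'=\alpha_j-\be_j$, which is independent of $j$. If $0\in E_j'$, then these $m$ edges $E_j$ all contain $p$ or all contain $p+\alpha'$, contrary to the hypothesis. So the variables $\xi_{E_j'}$ are unbounded below, as in (1). They are independent and have a common law, taken from a finite list. Hence $\EE\min_j\xi_{E_j'}\to-\infty$ uniformly as $m\to\infty$. Finally
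$$\xi_{E_j}\leq\max(\xi(p),\xi(p+\alpha'))+\xi_{E_j'},$$
and the first term on the right has bounded expectation. It remains to take $m$ large.
\end{proof}

From now on we fix $r=2\cdot17^3m_2+1$. Implied constants may depend on $r$, but not on $n$.

Let $\BB\subset V$ be the unit ball. For $u=(u_1,\dots,u_r)\in\BB^r$, let $\ell_i\in\RR^r$ again be the vector of $i$-th coordinates. Call $u$ \emph{typical} if:
\begin{enumerate}
\item[(T1)] $\|u(c)\|\geq\frac\kappa2|c|_2$ for all $c\in\RR^r$;
\item[(T2)] each of the $2^r$ open orthants contains some $\ell_i$;
\item[(T3)] the statements of Lemma~\ref{model} remain true when each expectation $\EE F(\xi_1,\dots,\xi_r)$ is replaced by $\sum_iF(\ell_i)$.
\end{enumerate}

\begin{lemma}\label{typical}
For some $c'>0$, the tuples that are not typical occupy a fraction $O(\exp(-c'n))$ of the volume of $\BB^r$.
\end{lemma}

\begin{proof}
There are $\eta>0$ and a finite list of positively homogeneous Lipschitz functions $F$ on $\RR^r$ such that $u$ is typical whenever
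$$\Bigl|\sum_iF(\ell_i)-\EE F(\xi_1,\dots,\xi_r)\Bigr|<\eta$$
for all $F$ in the list. For (T1) use \eqref{kappa} and the functions $\langle c,\ell\rangle^+$, with $c$ in a fine net of the unit sphere. For (T2) use the functions $\min_j(\pm\langle\be_j,\ell\rangle)^+$. Condition (T3) consists of finitely many strict inequalities.

Let $\omega$ be the fraction to be estimated. Let $H\subset(\RR^e)^r$ consist of the tuples
$$\bigl(e\,u_j+(0,\dots,0,s_j)\bigr)_{j=1}^r,\qquad u\text{ not typical},\quad 0\leq s_j\leq1.$$
Its volume is $\omega\bigl(\binom{2n}n(n+1)^n/n!\bigr)^r$. Give all $er$ coordinates independently the law of $\xi_1$. In each of the $r$ vectors above, the absolute values of the coordinates sum to at most $2e+1$. So the density on $H$ is at least $(4^{-e}\exp(-e-1))^r$. By Stirling's formula, $H$ has probability at least $\omega n^{-O(1)}$.

On the other hand, view a point of $H$ as $e$ samples of $(\xi_1,\dots,\xi_r)$. The average of $F$ over these samples is $\sum_iF(\ell_i)+O(1/e)$. For large $e$ and some $F$ in the list, it differs from its expectation by at least $\eta/2$. Each $F(\xi_1,\dots,\xi_r)$ has exponential tails, so Chernoff's inequality shows that $H$ has exponentially small probability.
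\end{proof}

\subsection{Intersections of simplices}

\begin{lemma}\label{volume}
Let $\Delta_0,\dots,\Delta_m$ be simplices of sizes $s_0,\dots,s_m\geq0$, and let $v_0$ be the volume of a simplex of size $1$. The set of $(p_1,\dots,p_m)\in V^m$ for which $\Delta_0,\Delta_1+p_1,\dots,\Delta_m+p_m$ have a common point has volume at most
$$\Bigl(2\prod_{j=0}^m(s_j+\tfrac12)\Bigr)^nv_0^m.$$
\end{lemma}

\begin{proof}
Enlarge each $\Delta_j=\Delta(b_j)$ by adding $\frac12$ to the first coordinate of $b_j$. If the original translates meet, the enlarged ones meet in a simplex of size at least $\frac12$, and so of volume at least $2^{-n}v_0$. By Fubini's theorem, the integral over $V^m$ of the volume of this intersection is $\prod_j\bigl((s_j+\frac12)^nv_0\bigr)$.
\end{proof}

\subsection{Proof of Theorem~\ref{frames}}
Fix $\beta>1$ so close to $1$ that
$$\beta^{r+4}\max\bigl(\exp(-c'),\tfrac{196}{256}\bigr)<1.$$
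Having a frame is invariant under dilation. We dilate the random lattice $\Lambda$, and renormalize volume so that its covolume is still $1$, in such a way that $\vol\BB=\beta^n$. Then
$$v_0=\beta^n\big/\tbinom{2n}n\leq(2n+1)(\beta/4)^n.$$

\smallskip
\emph{Choice of the vectors.} By Proposition~\ref{mean} and Chebyshev's inequality, outside an event of exponentially small probability, $\Lambda$ has more than $5^r$ points in $\BB$ and no nonzero vector of norm at most $\frac12$. By packing balls of radius $\frac14$, a subspace of dimension less than $r$ contains at most $5^{r-1}$ of these points. So $\Lambda\cap\BB$ contains $r$ linearly independent vectors.

We next show that, outside another event of exponentially small probability, \emph{every} linearly independent tuple $u\in(\Lambda\cap\BB)^r$ has the five properties below. Here $W$ is the real span of $u$. In each case we bound the expected number of failures by Proposition~\ref{mean}(1), applied to $u$ together with at most four further vectors that are independent modulo $W$. The simplex of an edge has size at most $2$, and there are $O(1)$ choices of directions.

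\begin{enumerate}
\item[(L1)] \emph{The tuple $u$ is typical and is a basis of $\Lambda\cap W$.} By Lemma~\ref{typical} the bound is $O(\beta^{rn}(\exp(-c'n)+2^{-n}))$.

\item[(L2)] \emph{Each point of $\Lambda\setminus W$ has distance more than $\frac12$ from $W$.} A point violating this can be translated by some $u(c)$, $c\in\ZZ^r$, to lie within $\frac12$ of the parallelepiped spanned by $u$. That region is covered by $O(1)$ balls of radius $\frac34$. The bound is $O(\beta^{(r+1)n}(3/4)^n)$.

\item[(L3)] \emph{The simplex $\Delta(b)$ of {\rm(F2)} contains no point of $\Lambda\setminus W$.} Its size is at most $2$, so the bound is $O(n\beta^{(r+1)n}2^{-n})$.

\item[(L4)] \emph{If the simplices of five edges have a common point, then the five images of these edges in $V/W$ are affinely dependent.} Translate one edge so that it starts at $0$, and use Lemma~\ref{volume} with $m=4$. Since $2(5/2)^5<196$, the bound is $O(n^4\beta^{(r+4)n}(196/256)^n)$.

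\item[(L5)] \emph{If the simplices of a fan with common endpoint $0$ intersect in a simplex of size at most $\frac1{10}$, then every edge whose simplex meets this intersection lies in $W$.} Use Lemma~\ref{volume} with $m=1$. Since $2\cdot\frac35\cdot\frac52=3$, the bound is $O(n\beta^{(r+1)n}(3/4)^n)$.
\end{enumerate}
All five bounds are exponentially small by the choice of $\beta$. It remains to prove that such a tuple $u$ is a frame. We identify $\Lambda\cap W$ with $\ZZ^r$ by (L1). By (T1), an edge in $W$ whose endpoints have norm at most $4$ is near.

\smallskip
\emph{Verification of {\rm(F1)}.} Choose one edge in each direction of a large set, and suppose that their simplices all contain a point $q$. All the endpoints are within distance $2$ of $q$, and so within distance $4$ of each other. By (L4), their images in $V/W$ lie in an affine subspace of dimension at most $3$. By (L2), distinct images are more than $\frac12$ apart in the quotient norm. Packing balls of radius $\frac14$ into a ball of radius $\frac{17}4$ shows that there are at most $17^3$ images.

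By the choice of $r$, some $m_2$ of the edges therefore form a fan and lie in a single coset of $W$. After a lattice translation they are near edges of $\ZZ^r$. The intersection of their simplices is nonempty, so its size is non-negative. This size is the sum that replaces the expectation in Lemma~\ref{model}(3). By (T3), some $m_1$ of these edges have a common endpoint. Translate again so that this endpoint is $0$.

By (T3) and Lemma~\ref{model}(2), the simplices of these $m_1$ edges intersect in a simplex of size less than $\delta$. It contains $0$ and $q$, so $\|q\|<\delta$. By (L5), all the chosen edges lie in $W$, and hence all are near. Let $\{p,p'\}$ be any one of them. Since $q\leq\max(p,p')$,
$$\sum_i\bigl(-\max(p_i,p_i')\bigr)^+\leq\sum_i(-q_i)^+=\|q\|<\delta.$$
By (T3) and Lemma~\ref{model}(1), $0$ is an endpoint of this edge. This proves (F1).

\smallskip
\emph{Verification of {\rm(F2)}.} By (L1) and (L3), a lattice point in $\Delta(b)$ has the form $u(c)$ with $c\in\ZZ^r$. By \eqref{b} it satisfies
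$$(c_1-\tfrac12)u_1+(c_2-\tfrac12)u_2+\sum_{j>2}c_ju_j\ \leq\ \tfrac12\bigl||u_1|-|u_2|\bigr|.$$
By (T2) there is a coordinate in which $u_1$ and $u_2$ are nonzero and every term on the left is non-negative. In that coordinate the left side is at least $\frac12(|u_1|+|u_2|)$, which exceeds the right side. This contradiction proves (F2), and completes the proofs of Theorem~\ref{frames} and of the Main Theorem. \qed

\begin{remark}
Our criteria are sufficient conditions only. We have not classified the Weierstrass semigroups with four generators, nor shown that the proportions in the Main Theorem converge as $N\to\infty$. Theorem~\ref{first} assumes acyclicity, so it does not settle \cite[Conjecture 2.6]{ES}, although acyclicity is automatic for the complexes of Proposition~\ref{quad}.
\end{remark}

\end{document}
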